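\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\db}{\bar\partial}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Asymptotic Cohomology\\ of Covering Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
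\maketitle

\begin{abstract}
Let $M$ be a Galois covering of a compact complex manifold $X$ of dimension $n$. The holomorphic Morse inequalities on $M$ bound the von Neumann dimension of the $L^2$ harmonic spaces of the powers $E^k$ of a line bundle. We prove that this dimension equals that of the corresponding cohomology group of $X$, up to an optimal error $O(k^{n-1})$, when $X$ is Moishezon, and for arbitrary $X$ in degrees $0$ and $n$. The same holds for free abelian coverings of K\"ahler manifolds. The method also shows that the upper limits defining the asymptotic cohomology of a complex projective manifold are limits. For general $X$ the equality fails in every degree $0<q<n$ as soon as $n\ge3$. The counterexamples come from a twistor space, and they disprove the converse to Demailly's inequalities on compact complex manifolds.
\end{abstract}

\section{Introduction}

The ample case suggests what to expect. Let $E$ be an ample line bundle on a projective manifold $X$ and let $M\to X$ be a Galois covering. For large $k$ the higher cohomology of $E^k$ vanishes, both on $X$ and in the $L^2$ sense on $M$. By Atiyah's index theorem \cite{At}, the von Neumann dimension of the space of $L^2$ holomorphic sections on $M$ is then exactly $\dim H^0(X,E^k)$; compare Koll\'ar \cite{Ko}. Without positivity, the index theorem controls only an alternating sum. We ask whether the individual terms still agree asymptotically.

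Throughout, $X$ is a compact connected hermitian manifold of complex dimension $n\geq1$ and $\pi:M\to X$ is a connected Galois covering with group $\Gamma$. We fix hermitian holomorphic bundles $E$ and $F$ on $X$, of ranks $1$ and $r$. For a hermitian holomorphic bundle $G$ on $X$, let $\mathcal H^q_{(2)}(M,\widetilde G)$ be the space of $L^2$ harmonic $(0,q)$-forms with values in $\widetilde G=\pi^*G$. Its $\Gamma$--dimension is the integral of $\sum_m|\varphi_m|^2$ over a fundamental domain, where $(\varphi_m)$ is an orthonormal basis. We put
$$
h^q_\Gamma(G)=\dim_\Gamma\mathcal H^q_{(2)}(M,\widetilde G),\qquad h^q(G)=\dim H^q(X,G).
$$

Todor and Chiose \cite{TC} extended Demailly's Morse inequalities \cite{De85} to coverings. If $u$ is the Chern form of $E$ and $X(u,q)$ is the set where $u$ has signature $(n-q,q)$, they proved that
\begin{equation}\label{morse}
h^q_\Gamma(E^k\otimes F)\le r\frac{k^n}{n!}\int_{X(u,q)}(-1)^qu^n+o(k^n),
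\end{equation}
together with the strong inequalities for alternating sums. Later work treats non-compact quotients \cite{TCM}, gives other proofs \cite{MM,LSW}, and improves the bound to $O(k^{n-q})$ for semipositive $E$ \cite{Wa}. Campana and Demailly \cite{CD} and Eyssidieux \cite{Ey} built an $L^2$ cohomology of coherent sheaves, with its vanishing theorems. These results determine the individual numbers $h^q_\Gamma$ when positivity concentrates the cohomology in one degree, and otherwise they give bounds. Our main theorem replaces the bounds by an equality, with no assumption on $E$.

\begin{theorem}\label{main}
Assume that one of the following conditions holds:

\noindent a) $X$ is Moishezon, for instance projective;

\noindent b) $q\in\{0,n\}$, or $n\le2$;

\noindent c) $X$ is K\"ahler and $\Gamma$ is free abelian.

\noindent Then there is a constant $C$, depending on $X$, $E$, $F$ but not on the covering, such that
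$$
\bigl|h^q_\Gamma(E^k\otimes F)-h^q(E^k\otimes F)\bigr|\le Ck^{n-1}\qquad\text{for all }k\ge1.
$$
\end{theorem}

In these cases every asymptotic inequality valid on $X$ passes to $M$, in particular \eqref{morse}. The exponent $n-1$ is optimal. Indeed, let $X$ be the product of an elliptic curve and $\PP^{n-1}$, let $M=\C\times\PP^{n-1}$, and let $E$ be the pull-back of $\cO(1)$. Then $h^0(E^k)=\binom{k+n-1}{n-1}$ and $h^0_\Gamma(E^k)=0$.

To describe the leading term we use K\"uronya's asymptotic cohomology \cite{Ku},
$$
\widehat h^q(E)=\limsup_{k\to\infty}\frac{n!}{k^n}\,h^q(E^k).
$$

\begin{theorem}\label{limit}
In cases a) and b) this upper limit is a limit. More precisely, uniformly in the covering,
$$
-Ck^{n-1}\le h^q_\Gamma(E^k\otimes F)-r\,\widehat h^q(E)\frac{k^n}{n!}\le o(k^n).
$$
\end{theorem}

For trivial $\Gamma$ and projective $X$, the limit was known to exist in degrees $0$ and $n$, on surfaces, and in special cases such as toric varieties. Its existence is asserted in passing in the introduction of \cite{De11}, but we know of no earlier proof, and the problem is recorded as open in \cite{Li}.

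Since $\widehat h^0(E)$ is the volume of $E$, we obtain the following sharp form of \cite[Corollary 1.2]{TC}.

\begin{corollary}
On every covering of every compact complex manifold,
$$
h^0_\Gamma(E^k\otimes F)=r\operatorname{vol}(E)\frac{k^n}{n!}+o(k^n).
$$
Thus the $L^2$ holomorphic sections have growth of order $k^n$ if and only if $E$ is big.
\end{corollary}

One would like to remove all hypotheses from Theorem \ref{main}, if necessary at the price of an error $o(k^n)$. This is impossible: condition b) lists exactly the pairs $(n,q)$ for which no hypothesis is needed.

\begin{theorem}\label{counter}
Let $n\ge3$ and $0<q<n$. There are a compact complex manifold $X$ of dimension $n$, a line bundle $E$ on $X$, a covering with group $\Gamma=\Z$ and a constant $c>0$ such that
$$
h^q_\Gamma(E^k)\le h^q(E^k)-ck^n\qquad\text{for all }k\ge2.
$$
Moreover, there is a unitary flat line bundle $P$ on $X$ with $h^q\bigl((E\otimes P)^k\bigr)=h^q_\Gamma(E^k)$ for all $k\ge1$.
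\end{theorem}

Demailly \cite[\S1]{De11} asked whether, on a compact complex manifold, $\widehat h^q$ always equals the infimum of the Morse integrals. The bundles $E$ and $E\otimes P$ have the same Chern forms, so the answer is negative.

\begin{corollary}
For $E$ and $P$ as in Theorem \ref{counter},
$$
\widehat h^q(E\otimes P)<\widehat h^q(E)\le\inf_u\int_{X(u,q)}(-1)^qu^n,
$$
where $u$ runs over the Chern forms of all smooth metrics on $E\otimes P$.
\end{corollary}

Our examples are not K\"ahler, and they do not decide Demailly's question for projective manifolds. We also leave open whether Theorem \ref{main} holds for arbitrary $\Gamma$ on non-projective K\"ahler manifolds of dimension at least $3$.

\section{$\Gamma$--dimension and Comparison Estimates}

Let $\cN$ be the von Neumann algebra of $\Gamma$. Following \cite{CD,Ey}, let $\cL$ be the sheaf on $X$ whose sections over an open set $\Omega$ are the holomorphic functions on $\pi^{-1}(\Omega)$ that are square integrable over each compact subset of $\Omega$. Locally, $\cL$ is the sheaf of holomorphic maps to $\ell^2\Gamma$. It is a sheaf of $\cO_X\otimes\cN$-modules. We write $\cL_0$ for the corresponding sheaf of the disconnected covering $X\times\Gamma$.

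We rely on three known results.

\begin{proposition}[{\cite[Chapter 6]{Lu}; see also \cite[Appendix A]{KPV}}]\label{luck}
The $\Gamma$--dimension of Hilbert modules extends to a function on all $\cN$-modules, with values in $[0,\infty]$, which is additive on short exact sequences.
\end{proposition}

\begin{proposition}[{\cite[Propositions 3.3 and 3.5]{CD}}]\label{cd}
The group $H^q(X,\cL\otimes G)$ is the unreduced $L^2$ Dolbeault cohomology of $\widetilde G$. If $\mu:X'\to X$ is a modification with $X'$ smooth and $\cL'$ belongs to the induced covering of $X'$, then
$$H^q(X',\cL'\otimes\mu^*G)\cong H^q(X,\cL\otimes G).$$
\end{proposition}

The second assertion is the Leray spectral sequence of \cite{CD}, combined with $\mu_*\cO_{X'}=\cO_X$ and $R^j\mu_*\cO_{X'}=0$ for $j>0$.

The third result is the homological perturbation lemma; see \cite{Cr}. Let $D$ be a positive multiple of $\db$, acting on the space $\Omega^\bullet$ of smooth $G$-valued $(0,\bullet)$-forms on $X$. Let $\Pi$ be the spectral projection of $\square=DD^*+D^*D$ for an interval $[0,\lambda]$. Put $L^\bullet=\Pi\Omega^\bullet$ and $T=D^*\square^{-1}(1-\Pi)$.

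\begin{proposition}\label{hpl}
Let $\delta$ be exterior multiplication by a $\db$-closed $(0,1)$-form, with $\|\delta\|\,\|T\|<1$. Then $d_\delta=D+\Pi(1+\delta T)^{-1}\delta$ is a differential on $L^\bullet$. The operators $i_\delta=(1+T\delta)^{-1}|_{L^\bullet}$ and $p_\delta=\Pi(1+\delta T)^{-1}$ are chain maps between $(L^\bullet,d_\delta)$ and $(\Omega^\bullet,D+\delta)$. With $T_\delta=T(1+\delta T)^{-1}$ one has
$$
p_\delta i_\delta=1,\qquad 1-i_\delta p_\delta=(D+\delta)T_\delta+T_\delta(D+\delta).
$$
\end{proposition}

We also recall that for $\Gamma=\Z^d$ the Fourier transform gives
\begin{equation}\label{floquet}
h^q_\Gamma(G)=\int_{\widehat\Gamma}h^q(G\otimes P_\chi)\,d\chi ,
\end{equation}
where $P_\chi$ is the flat line bundle of the unitary character $\chi$. If $\chi=\exp(2\pi i\int a)$ for a closed real $1$-form $a$, then $P_\chi$ is, up to the sign of $a$, the trivial smooth bundle with the operator $\db+2\pi i\,a^{0,1}$.

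\begin{lemma}\label{dim}
We have $\dim_\Gamma H^q(X,\cL\otimes G)=h^q_\Gamma(G)$ and $\dim_\Gamma H^q(X,\cL_0\otimes G)=h^q(G)$. For fixed $G$, the number $h^q_\Gamma(G)$ is bounded independently of the covering.
\end{lemma}

\begin{proof}
The spectral projection of the Laplacian for $[0,1]$ is an $\cN$-linear homotopy equivalence from the $L^2$ Dolbeault complex to a complex $(L^\bullet,d)$ of Hilbert modules of finite $\Gamma$--dimension. The reduced cohomology of this complex is the harmonic space \cite[\S3]{TC}. By Proposition \ref{luck}, its unreduced cohomology has dimension
$$\dim_\Gamma\ker d^q+\dim_\Gamma\ker d^{q-1}-\dim_\Gamma L^{q-1}.$$
By the polar decomposition, the reduced cohomology has the same dimension. For $X\times\Gamma$ the harmonic space is $\ell^2\Gamma\otimes H^q(X,G)$. Finally, interior elliptic estimates on evenly covered balls give $|v(x)|\le C\|v\|$ for harmonic $v$, with $C$ independent of the covering. This bounds $\sum_m|\varphi_m(x)|^2$.
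\end{proof}

In the next two statements $X$ is either a complex projective manifold with its usual topology, or a smooth projective variety over an algebraically closed field with the Zariski topology. Sheaves are modules over $\cO_X\otimes\cN$, with the dimension $\dim_\Gamma$, or over $\cO_X$, with the ordinary dimension. For a bounded complex $\cK$ of sheaves, let $h^q(\cK)$ be the dimension of its $q$-th hypercohomology, and let $b(\cK)=\sum_qh^q(\cK)$. In a distinguished triangle, each of the three numbers $b$ is at most the sum of the other two. When they are finite, a morphism $\sigma:\cK\to\cK'$ satisfies
\begin{equation}\label{cone}
|h^q(\cK)-h^q(\cK')|\le b(\Cone\sigma).
\end{equation}

Write $E=A_1\otimes A_2^{-1}$ with $A_1$, $A_2$ very ample. Choose general sections $s_{ij}\in H^0(X,A_i)$, for $i=1,2$ and $1\le j\le n$, so that the set
$$
S=\bigcup_{(i_1,\dots,i_n)\in\{1,2\}^n}\{s_{i_11}=\dots=s_{i_nn}=0\}
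$$
is finite. For $a\in\Z^2$ put $A^a=A_1^{a_1}\otimes A_2^{a_2}$ and $|a|=|a_1|+|a_2|$. Let
$$\beta(\cK)=\max_{|a|\le n}b(\cK\otimes A^a).$$
The following lemma is a version for complexes of the usual restriction to divisors, as in \cite{Ku}. It requires no coherence.

\begin{lemma}\label{koszul}
There is a constant $C_n$ such that, if $\beta(\cK)<\infty$, $t$ is a positive integer and $|a|\le t$, then:

\noindent i) $b(\cK\otimes A^a)\le C_n\beta(\cK)\,t^n$;

\noindent ii) $|h^q(\cK\otimes A^a\otimes A_i)-h^q(\cK\otimes A^a)|\le C_n\beta(\cK)\,t^{n-1}$;

\noindent iii) $b(\cK\otimes A^a)\le C_n\beta(\cK)\,t^{n-1}$ if the stalks of $\cK$ at the points of $S$ are exact.
\end{lemma}

\begin{proof}
Define complexes $\cK_I$, for words $I$ of length $m\le n$ in the letters $1,2$, by $\cK_\emptyset=\cK$ and
$$
\cK_{Ii}=\Cone\bigl(s_{i,m+1}:\cK_I\otimes A_i^{-1}\to\cK_I\bigr).
$$
Let $f_m(t)$ be the maximum of $b(\cK_I\otimes A^a)$ over words of length $m$ and $|a|\le t$. Then $f_m(0)\le2^m\beta(\cK)$. Going from $0$ to $a$ in $|a|$ unit steps, we get
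$$
f_m(t)\le f_m(0)+t\,f_{m+1}(t)\qquad(m<n).
$$

If $I$ has length $n$, then $\cK_I$ is exact outside $S$, since at such a point one of the sections used is a unit. Its hypercohomology is therefore the sum of the cohomologies of its stalks at the points of $S$. Twisting by a line bundle does not change these, so $f_n(t)=f_n(0)$. Under the hypothesis of iii) the stalks at $S$ are exact too, and $f_n(t)=0$.

Descending induction gives $f_m(t)\le C_n\beta(\cK)t^{n-m}$, with one power of $t$ less in case iii). Taking $m=0$ proves i) and iii). By \eqref{cone}, the left side of ii) is at most $f_1(t+1)$.
\end{proof}

Applying \eqref{cone} and part iii) to the cone of $\sigma$, we obtain our basic estimate.

\begin{proposition}\label{compare}
Let $\sigma:\cV\to\cW$ be a morphism of sheaves which is bijective on the stalks at $S$, with $\beta(\cV)$ and $\beta(\cW)$ finite. Then for all $k\ge1$,
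$$
|h^q(\cV\otimes E^k)-h^q(\cW\otimes E^k)|\le 2^{n-1}C_n\bigl(\beta(\cV)+\beta(\cW)\bigr)k^{n-1}.
$$
\end{proposition}

We now construct such a morphism between the trivial covering and the given one.

\begin{lemma}\label{interp}
Let $X$ be a complex projective manifold. There is an integer $l\geq0$ such that, for every covering, there is a morphism of $\cO_X\otimes\cN$-modules
$$
\sigma:(\cL_0\otimes A_1^{-l})^{\oplus r}\longrightarrow\cL\otimes F
$$
which is bijective on the stalks at $S$.
\end{lemma}

\begin{proof}
Let $\omega$ be a K\"ahler form in the class of $A_1$. For $x\in S$ take coordinates $z_x$ centred at $x$ and a cut-off function $\chi_x\ge0$ equal to $1$ near $x$, with small disjoint supports. The weights
$$\psi_\varepsilon=n\sum_{x\in S}\chi_x\log(|z_x|^2+\varepsilon),\qquad 0<\varepsilon\le1,$$
satisfy $i\partial\db\psi_\varepsilon\ge-C\omega$ uniformly. Choose $l$ so large that, with $G=F\otimes A_1^l$, the curvature of $G\otimes K_X^{-1}$ for each weight $e^{-\psi_\varepsilon}$ is at least $\omega$ in the sense of Nakano. This choice does not involve the covering.

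Let $\cB=\mathcal H^0_{(2)}(M,\widetilde G)$. The restriction $R:\cB\to\ell^2(\pi^{-1}S,\widetilde G)$ is bounded and $\Gamma$-equivariant. We claim that it is onto. Given square summable values on $\pi^{-1}S$, extend them to a smooth $L^2$ section $v_0$, holomorphic near $\pi^{-1}S$, using the same frame and cut-off on every sheet. The norms of $\db v_0$ for the weights $e^{-\psi_\varepsilon}$ are bounded. Since $M$ is complete, the $L^2$ estimates of \cite{AV} and a weak limit give $v_1$ with $\db v_1=\db v_0$ and $\int|v_1|^2e^{-\psi_0}<\infty$. Then $v_1$ vanishes on $\pi^{-1}S$, and $v_0-v_1\in\cB$ has the given values.

Thus $R^*(RR^*)^{-1}$ is a bounded equivariant right inverse of $R$. For each $x\in S$ choose an equivariant isomorphism $\ell^2(\Gamma)^r\to\ell^2(\pi^{-1}x,\widetilde G)$. Composing these isomorphisms with the right inverse, we get a bounded equivariant map $J:\ell^2(\Gamma)^r\to\cB$. For $x\in X$ put
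$$\sigma(x)\xi=(J\xi)|_{\pi^{-1}x}.$$
In a local trivialization, $\sigma(x)$ is a bounded operator on $\ell^2(\Gamma)^r$ commuting with $\Gamma$, and hence with $\cN$. As a function of $x$ it is locally bounded and weakly holomorphic, so it is holomorphic in norm. It is invertible at the points of $S$, and therefore has a holomorphic inverse near them.
\end{proof}

\section{Asymptotic Equalities}

We begin with the manifolds that have too few meromorphic functions for the preceding method. The proof adapts Siegel's lemma; see \cite[\S2.2]{MM}.

\begin{lemma}\label{siegel}
If $X$ is not Moishezon, then $h^0_\Gamma(E^k\otimes F)\le Ck^{n-1}$, with $C$ independent of the covering.
\end{lemma}

\begin{proof}
Put $G=E^k\otimes F$ and assume that $\cB=\mathcal H^0_{(2)}(M,\widetilde G)$ is not zero. Its elements are bounded, by the mean value inequality. Choose $v_1,\dots,v_\rho\in\cB$, with $\rho$ maximal, such that $w_0=v_1\wedge\dots\wedge v_\rho\not\equiv0$. Every $v\in\cB$ can be written as $\sum f_jv_j$. By Cramer's rule, each coefficient $f_j$ has the form $w/w_0$, where $w$ is a wedge of $\rho$ elements of $\cB$.

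These wedges are $L^2$, and they generate a $\Gamma$-invariant coherent subsheaf of rank one of $\Lambda^\rho\widetilde G$. Its double dual descends to a line bundle $G'$ on $X$. The wedges are also $L^2$ as sections of $\widetilde G'$, because division by a fixed holomorphic function is continuous from $L^2$ of a ball to $L^2$ of a smaller ball.

Suppose that $n$ of the coefficients, say $w_1/w_0,\dots,w_n/w_0$, have generically independent differentials. The series $\sum_{\gamma\in\Gamma}\sum_{j=0}^n|\gamma^*w_j|^2$ converges and defines a singular metric on $G'$. Its curvature current is positive, and is smooth and strictly positive on some open set. By Popovici's theorem \cite{Po}, a line bundle with a positive curvature current whose absolutely continuous part has positive volume is big. So $X$ is Moishezon, a contradiction.

Hence, near a general point of $M$, there are coordinates in which all the coefficients $f_j$ are independent of $z_n$. Let $J^N_y$ be the space of $N$-jets at $y$ of elements of $\cB$. We have shown that
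\begin{equation}\label{jets}
\dim J^N_y\le r\binom{N+n-1}{n-1}
\end{equation}
for $y$ in an open set. This inequality expresses the vanishing of holomorphic minors, so it holds for all $y\in M$.

Take finitely many evenly covered coordinate balls, with centres $x_i$, such that $E$ and $F$ are trivial near their closures and the balls of half the radius cover $X$. Suppose that the $N$-jet of $v\in\cB$ vanishes at all points above the $x_i$. The Schwarz lemma gives
$$\sup_M|v|\le C_0^k\,2^{-N}\sup_M|v|,$$
where $C_0$ depends only on the data on $X$. So $v=0$ if $N=C_1k$ with $C_1$ a large integer. Choosing $y_i$ above $x_i$, we get a bounded equivariant injection $\cB\to\bigoplus_i\ell^2\Gamma\otimes J^N_{y_i}$. The lemma follows from \eqref{jets}.
\end{proof}

\begin{proposition}\label{ab}
In cases a) and b) of Theorem \ref{main} there is a constant $C$, independent of the covering, such that
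$$|h^q_\Gamma(E^k\otimes F)-r\,h^q(E^k)|\le Ck^{n-1}.$$
\end{proposition}

\begin{proof}
Let $X$ be Moishezon. By Proposition \ref{cd} we may pass to a modification and assume that $X$ is projective. Apply Proposition \ref{compare} to the morphism of Lemma \ref{interp}. By Lemma \ref{dim}, the numbers $\beta$ of both sheaves are bounded independently of the covering, and
$$
|h^q_\Gamma(E^k\otimes F)-r\,h^q(E^k\otimes A_1^{-l})|\le Ck^{n-1}.
$$
Lemma \ref{koszul} ii) removes the factor $A_1^{-l}$.

Now suppose that $X$ is not Moishezon. The Hodge star operator gives $h^n_\Gamma(G)=h^0_\Gamma(K_X\otimes G^*)$. By Lemma \ref{siegel}, both $h^q_\Gamma(E^k\otimes F)$ and $h^q(E^k)$ are therefore $O(k^{n-1})$ for $q=0$ and $q=n$. If $n=2$, Atiyah's theorem and the Riemann--Roch formula then give
\begin{equation}\label{surface}
h^1_\Gamma(E^k\otimes F)=-\tfrac r2\,c_1(E)^2k^2+O(k).
\end{equation}
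The same formula holds for trivial $\Gamma$ and $F$, which completes the proof.
\end{proof}

Case c) needs a different argument. We count the zeros of a holomorphic map which is almost periodic in size, using Jensen's formula as in \cite{Bo}. The comparison of singular values is that of Gromov and Shubin \cite{GS}.

\begin{proposition}\label{kahler}
Let $X$ be K\"ahler. There is a constant $C$ such that, for all $P\in\operatorname{Pic}^0(X)$ and all $k\geq1$,
$$|h^q(E^k\otimes F\otimes P)-h^q(E^k\otimes F)|\le Ck^{n-1}.$$
\end{proposition}

\begin{proof}
Identify the space of harmonic $(0,1)$-forms with $\C^g$; we may assume $g>0$. The bundles $P$ are given by the operators $\db+\theta$ with $\theta\in\C^g$. As $X$ is K\"ahler, the forms $2\pi i\,a^{0,1}$, where $a$ is harmonic with integer periods, form a lattice $\Lambda$ of full rank. If $\theta'-\theta\in\Lambda$, then $\db+\theta$ and $\db+\theta'$ are conjugate under multiplication by a function of modulus one. Fix a closed ball $B_0$ about $0$ which contains a fundamental domain of $\Lambda$. By semicontinuity it suffices to treat large $k$.

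Apply Proposition \ref{hpl} to $G=E^k\otimes F$, with
$$D=k^{-1/2}\db,\qquad\lambda=1,\qquad\delta=k^{-1/2}\theta\wedge.$$
Then $\|T\|\le1$, and $\dim L^\bullet=O(k^n)$ by Demailly's eigenvalue estimate \cite{De85}. We have $\|\delta\|\le1/2$ on a ball $|\theta|<R=c\sqrt k$. On this ball the operators $d_\theta$, $i_\theta$, $p_\theta$, $T_\theta$ are holomorphic in $\theta$ and have norm at most $2$.

Let $\theta$ and $\theta'$ be points of this ball with $\theta'-\theta\in\Lambda$. The unitary conjugation gives chain maps $\phi$ and $\phi'$ between $(L^\bullet,d_\theta)$ and $(L^\bullet,d_{\theta'})$, with
$$
\|\phi\|,\|\phi'\|\le4,\qquad 1-\phi'\phi=d_\theta s+sd_\theta,\qquad\|s\|\le8.
$$
The two complexes have the same cohomology, so $d=d^q_\theta$ and $d'=d^q_{\theta'}$ have the same rank. Let $\sigma_1\le\sigma_2\le\cdots$ and $\sigma'_1\le\sigma'_2\le\cdots$ be their non-zero singular values. We claim that
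\begin{equation}\label{sing}
\sigma'_i\le32\,\sigma_i .
\end{equation}
This is clear if $\sigma_i>1/16$. Otherwise, let $v\perp\ker d$ lie in the span of the first $i$ singular vectors of $d$. Then $|d'\phi v|\le4\sigma_i|v|$, while
$$
\dist(\phi v,\ker d')\ge\tfrac14\dist(\phi'\phi v,\ker d)\ge\tfrac14(1-8\sigma_i)|v|\ge\tfrac18|v|.
$$
The min-max principle on $L^q/\ker d'$ gives \eqref{sing}.

Let $\rho$ be the maximal rank of $d^q_\theta$ on the ball. The function
$$\psi(\theta)=\log\Bigl\|\textstyle\bigwedge^\rho d^q_\theta\Bigr\|$$
is plurisubharmonic and not identically $-\infty$. Let $\theta_1$ be a point where $\psi|_{B_0}$ is maximal. By \eqref{sing},
\begin{equation}\label{upper}
\psi(\theta)\le\psi(\theta_1)+\rho\log32\qquad(|\theta|<R).
\end{equation}

Suppose that $\rank d^q_{\theta_0}=\rho-j$ for some $\theta_0\in B_0$. The rank is the same at all points of $\theta_0+\Lambda$ in the ball, so $\bigwedge^\rho d^q_\theta$ vanishes there to order at least $j$. Hence $\psi$ has Lelong number at least $j$ at these points. The measure $\Delta\psi$ therefore has mass at least $c_1j$ in a ball of fixed small radius about each of them. For $R/4\le t\le R/2$, it has mass at least $c_2jt^{2g}$ in $B(\theta_1,t)$. By Jensen's formula, the mean of $\psi$ on $\partial B(\theta_1,R/2)$ exceeds $\psi(\theta_1)$ by
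$$
c_3\int_0^{R/2}t^{1-2g}\,\Delta\psi\bigl(B(\theta_1,t)\bigr)\,dt\ge c_4\,jR^2 .
$$
Together with \eqref{upper}, this gives $j\le C\rho/R^2=O(k^{n-1})$. Finally,
$$h^q(E^k\otimes F\otimes P)=\dim L^q-\rank d^q_\theta-\rank d^{q-1}_\theta,$$
and we have shown that each rank varies by $O(k^{n-1})$ on $B_0$.
\end{proof}

Cases a) and b) of Theorem \ref{main} follow from Proposition \ref{ab}, applied to the given covering and to the trivial one. Case c) follows from Proposition \ref{kahler} and \eqref{floquet}.

\medskip
For Theorem \ref{limit} we apply Proposition \ref{compare} to the Frobenius morphism in place of a covering. Comparing the Frobenius direct image with a sum of line bundles goes back to Monsky \cite{Mo}. Regularity bounds that are uniform in the characteristic were used by Arapura \cite{Ar} and Totaro \cite{To} to prove vanishing theorems over $\C$.

\begin{proposition}\label{frob}
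Let $X$ be a complex projective manifold. There is a constant $C$ such that
$$
h^q(E^k)\ge\widehat h^q(E)\frac{k^n}{n!}-Ck^{n-1}\qquad\text{for all }k\ge1.
$$
\end{proposition}

\begin{proof}
Choose a model of $X$, $A_i$ and $s_{ij}$ over a finitely generated subring $\mathcal R\subset\C$. Let $X_t$ denote the geometric fibre over a closed point $t$ of $\operatorname{Spec}\mathcal R$. After localizing $\mathcal R$, we may assume that the family is smooth and projective with connected fibres, that the $A_i$ are very ample on each $X_t$, and that each set $S_t$ has at most $N$ points. By semicontinuity, $\beta(\cO_{X_t})$ is bounded independently of $t$. By relative Serre vanishing there is $m_0$ such that $H^i(X_t,A_1^m)=0$ for all $t$, all $i>0$ and all $m\ge m_0$.

Let $t$ have characteristic $p\ge m_0$, and let $\cW$ be the direct image of $\cO_{X_t}$ under the absolute Frobenius. It is locally free of rank $p^n$, and
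$$h^q(\cW\otimes G)=h^q(X_t,G^p)$$
for every line bundle $G$. In particular $H^i(\cW\otimes A_1^{n+1-i})=0$ for $i>0$. By Mumford's regularity theorem, $\cW\otimes A_1^{n+1}$ is globally generated.

For each $x\in S_t$ there is a section of $A_1^N$ which vanishes on $S_t\setminus\{x\}$ and not at $x$. So, with $l=n+1+N$, the sections of $\cW\otimes A_1^l$ take arbitrary values on $S_t$. This gives a morphism
$$\cV=(A_1^{-l})^{\oplus p^n}\longrightarrow\cW$$
which is bijective on the stalks at $S_t$. By Lemma \ref{koszul} i) for $\cO_{X_t}$, both $\beta(\cV)$ and $\beta(\cW)$ are at most $Cp^n$. Proposition \ref{compare} and Lemma \ref{koszul} ii) now give
\begin{equation}\label{charp}
\bigl|h^q(X_t,E^{pk})-p^n\,h^q(X_t,E^k)\bigr|\le Cp^nk^{n-1},
\end{equation}
with $C$ independent of $t$, $p$ and $k$.

Fix $k$. We have $h^q(X_t,E^k)=h^q(X,E^k)$ for $t$ in a non-empty open subset of $\operatorname{Spec}\mathcal R$. This subset contains closed points of every sufficiently large characteristic. By semicontinuity and \eqref{charp}, for all large primes $p$,
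$$
h^q(X,E^{pk})\le h^q(X_t,E^{pk})\le p^n\bigl(h^q(X,E^k)+Ck^{n-1}\bigr).
$$
Given a large integer $m$, let $p$ be the largest prime with $pk\le m$. The prime number theorem gives $m-pk=o(m)$. By Lemma \ref{koszul} ii), $h^q(X,E^m)=h^q(X,E^{pk})+o(m^n)$. Therefore
$$
\frac{\widehat h^q(E)}{n!}=\limsup_{m\to\infty}\frac{h^q(X,E^m)}{m^n}\le\frac{h^q(X,E^k)}{k^n}+\frac Ck. \qedhere
$$
\end{proof}

For Moishezon $X$, Theorem \ref{limit} now follows from Propositions \ref{ab} and \ref{frob}, applied on a projective modification. In the remaining cases it follows from Lemma \ref{siegel}, duality and \eqref{surface}.

\section{Twistor Counterexamples}

We recall the twistor construction for conformally flat manifolds \cite{AHS}. Let $\T=\mathbb H^2=\C^4$. The orientation preserving conformal group of $S^4=\mathbb H\PP^1$ is $\mathrm{SL}_2(\mathbb H)/\{\pm1\}$. A point of $S^4$ is a complex $2$-plane $U\subset\T$. With $Q=\T/U$, the complexified tangent space at this point is $\Hom(U,Q)$. The spaces of lines $\PP(\T^*)$ and $\PP(\T)$ are fibred over $S^4$, with fibres $\PP(U^\perp)$ and $\PP(U)$.

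Let $N$ be a closed oriented conformally flat $4$-manifold. Gluing these fibrations along an atlas of $N$ gives two compact complex threefolds $f_\pm:Z_\pm\to N$. They are the twistor spaces for the two orientations of $N$. An orientation reversing conformal diffeomorphism of $N$ lifts to a biholomorphism $Z_-\to Z_+$.

On either threefold let $E$ be the anticanonical bundle, which is locally $\cO(4)$. Fix $k\ge1$ and put $m=4k$. Let $V_+$ and $V_-$ be the flat bundles on $N$ associated with $\Sym^m\T$ and $\Sym^m\T^*$. They are dual to each other, and their fibres are the spaces of sections of $\cO(m)$ on $\PP(\T^*)$ and $\PP(\T)$. Pulling back a form, evaluating its coefficients and taking the $(0,j)$-part defines chain maps
$$
\Psi_\pm:\Omega^j(N,V_\pm)\longrightarrow\Omega^{0,j}(Z_\pm,E^k).
$$
The next lemma uses the techniques of the Penrose transform \cite{BE}.

\begin{lemma}\label{penrose}
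Let $\alpha_\pm\in\Omega^2(N,V_\pm)$ be closed forms such that $\Psi_+\alpha_+$ and $\Psi_-\alpha_-$ are both $\db$-exact. Then $\int_N\langle\alpha_+\wedge\alpha_-\rangle=0$.
\end{lemma}

\begin{proof}
We shall show that $\alpha=\alpha_+$ is cohomologous to a form with values in the subbundle $\Sym^mU$. Exchanging $\T$ and $\T^*$, the same argument shows that $\alpha_-$ is cohomologous to a form with values in $\Sym^mU^\perp$. These subbundles annihilate each other, so the lemma will follow. In the fibrewise formulas below we omit powers of $\det U$ and $\det Q$.

\smallskip
\emph{Step 1: reduction to $\Psi_+\alpha=0$.} Let $\Lambda^j$ be the bundle of complex $j$-forms on $N$. Then $\Lambda^1\cong\Lambda^3\cong U\otimes Q$ and $\Lambda^2\cong\Sym^2U\oplus\Sym^2Q$. Let $B$ be the bundle of $(0,1)$-forms on $Z_+$ that vanish along the fibres of $f_+$.

Consider a point $z$ of a fibre $\ell=\PP(Q^*)$. A tangent vector $\xi\in\Hom(U,Q)$ of $N$ corresponds to the normal vector $-z\circ\xi$ to $\ell$ at $z$. So the vectors of type $(0,1)$ form the subspace $\Hom(U,\ker z)$. Hence
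$$B|_\ell=U\otimes\cO(1),\qquad\Lambda^2B|_\ell=\cO(2),$$
and the forms $(f_+^*\vartheta)^{0,1}$, for $\vartheta\in\Omega^1(N)$, are holomorphic sections of $B|_\ell$. At a point of $N$, the map $\Psi_+$ is thus given by the natural surjections
\begin{align*}
\Lambda^1\otimes V_+&\to\Lambda^1\otimes\Sym^mQ\to H^0(\ell,B\otimes\cO(m))=U\otimes\Sym^{m+1}Q,\\
\Lambda^2\otimes V_+&\to\Lambda^2\otimes\Sym^mQ\to H^0(\ell,\Lambda^2B\otimes\cO(m))=\Sym^{m+2}Q.
\end{align*}

Write $\Psi_+\alpha=\db v$. Since $H^1(\ell,\cO(m))=0$, we can solve $\db$ along the fibres, smoothly in the base. After subtracting a $\db$-exact form, we may thus assume that $v$ is a section of $B\otimes E^k$. Locally $v=\sum_{\nu=1}^2v_\nu(f_+^*\vartheta_\nu)^{0,1}$, where the two forms are a frame of $B$. Both $\db v$ and $\db(f_+^*\vartheta_\nu)^{0,1}=(f_+^*d\vartheta_\nu)^{0,2}$ take values in $\Lambda^2B$. So the $v_\nu$ are holomorphic along the fibres. By the first surjection, $v=\Psi_+\eta$ for some $\eta\in\Omega^1(N,V_+)$. Replacing $\alpha$ by $\alpha-d\eta$, we obtain $\Psi_+\alpha=0$.

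\smallskip
\emph{Step 2: reduction to $\Sym^mU$.} Let $V^i\subset V_+$ be spanned by the products with at least $i$ factors in $U$. Put
$$W^i=V^i/V^{i+1}=\Sym^iU\otimes\Sym^{m-i}Q.$$
The differential maps $\Omega^j(V^{i+1})$ to $\Omega^{j+1}(V^i)$ and induces bundle maps
$$\kappa:\Lambda^j\otimes W^{i+1}\to\Lambda^{j+1}\otimes W^i.$$
At each point, $\kappa$ is the differential computing the cohomology of the abelian Lie algebra $\Hom(U,Q)\subset\mathfrak{sl}_4$ with coefficients in $\Sym^m\T$.

By Kostant's theorem \cite{Kos}, the cohomology in degree $j$ has one irreducible $\mathrm{SL}(U)\times\mathrm{SL}(Q)$-component for each $j$-dimensional Schubert cell of the Grassmannian of $2$-planes in $\C^4$. For $j=2$ there are two such cells. The modules
$$\Sym^{m+2}Q\subset\Lambda^2\otimes W^0,\qquad\Sym^{m+2}U\subset\Lambda^2\otimes W^m$$
do not occur in any $\Lambda^1\otimes W^i$ or $\Lambda^3\otimes W^i$, so they are these two components. Consequently the complex is exact at $\Lambda^2\otimes W^i$ for $0<i<m$. Also, the image of $\kappa$ in $\Lambda^2\otimes W^0$ is the kernel of the projection onto $\Sym^{m+2}Q$.

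As $\Psi_+\alpha=0$, the class of $\alpha$ in $\Lambda^2\otimes W^0$ lies in the image of $\kappa$. Subtracting $d\eta$ for a suitable $\eta\in\Omega^1(V^1)$, we arrange that $\alpha\in\Omega^2(V^1)$. Suppose now that $\alpha\in\Omega^2(V^i)$ with $0<i<m$. Since $d\alpha=0$, its class in $\Lambda^2\otimes W^i$ is $\kappa$-closed, hence $\kappa$-exact. So we can move $\alpha$ into $\Omega^2(V^{i+1})$ in the same way. The process ends with $V^m=\Sym^mU$.
\end{proof}

The manifold $N$ comes from the following theorem.

\begin{theorem}[{Kapovich \cite[Theorem 1.1 and \S4]{Ka}}]\label{kap}
For every closed connected spin $4$-manifold $Y$ there are a closed orientable $4$-manifold $Y'$ and a flat conformal structure on $Y\#Y'$ whose holonomy is trivial on $\pi_1(Y)$.
\end{theorem}

The assertion about the holonomy is established in Kapovich's proof, where the structure on the complement of a ball in $Y$ is induced by an immersion into $\mathbb R^4$.

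\begin{proposition}\label{cup}
There are a closed oriented conformally flat $4$-manifold $N$ and a closed $1$-form $a$ on $N$, with group of periods $\Z$, such that for every $k\ge1$ the map
$$
(f_+^*a)^{0,1}\wedge\;:H^1(Z_+,E^k)\longrightarrow H^2(Z_+,E^k)
$$
has rank at least $\frac12\binom{4k+3}3$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{kap} to the real $4$-torus $Y$. Let $\Omega\subset Y\#Y'$ be the complement of a closed ball in $Y$. Remove a small round ball away from $\overline\Omega$, and double along the boundary sphere. We get a closed oriented conformally flat manifold $N$. It has an orientation reversing conformal involution $\tau$ with $\Omega\cap\tau\Omega=\emptyset$, and its holonomy is trivial over $\Omega$.

Represent a basis of $H^1(Y,\Z)$ by closed forms $a_1,\dots,a_4$ with compact support in $\Omega$, and extend them by zero to $N$. Then $\int_Na_1\wedge\dots\wedge a_4=\pm1$. Put $a=a_1+\tau^*a_3$. Its group of periods is $\Z$. On $\Omega$ we have $a=a_1$ and $\tau^*a=a_3$.

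The bundles $V_\pm$ are trivial over $\Omega$. Their spaces of flat sections over $\Omega$ are dual to each other and have dimension $\binom{4k+3}3$. For such sections $s_\pm$, consider the closed forms on $N$
$$
\alpha_+=a_1\wedge a_2\otimes s_+,\qquad\alpha_-=a_3\wedge a_4\otimes s_- .
$$
They satisfy $\int_N\langle\alpha_+\wedge\alpha_-\rangle=\pm\langle s_+,s_-\rangle$. By Lemma \ref{penrose}, the kernels of the two maps
$$s_\pm\longmapsto[\Psi_\pm\alpha_\pm]\in H^2(Z_\pm,E^k)$$
are orthogonal. The ranks of these maps therefore add up to at least $\binom{4k+3}3$. On the other hand,
$$
\Psi_+\alpha_+=(f_+^*a)^{0,1}\wedge\Psi_+(a_2\otimes s_+),\qquad
\Psi_-\alpha_-=(f_-^*\tau^*a)^{0,1}\wedge\Psi_-(a_4\otimes s_-).
$$
So the two ranks are bounded by the ranks of multiplication by $(f_+^*a)^{0,1}$ on $H^1(Z_+,E^k)$ and by $(f_-^*\tau^*a)^{0,1}$ on $H^1(Z_-,E^k)$. These last ranks are equal, because $\tau$ lifts to a biholomorphism $Z_-\to Z_+$.
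\end{proof}

It remains to convert this large cup product into a drop in cohomology. We use the derivative argument of Green and Lazarsfeld \cite{GL}.

\begin{proof}[Proof of Theorem \ref{counter}]
Take $N$ and $a$ from Proposition \ref{cup}. Let $X=Z_+$, and let $M$ be the infinite cyclic covering defined by $f_+^*a$. Put $\theta=2\pi i(f_+^*a)^{0,1}$. For $t\in\C$, let $P_t$ be the line bundle given by $\db+t\theta$. It is unitary flat when $t$ is real.

Apply Proposition \ref{hpl} with $\lambda=0$. For small $t$, the cohomology of $E^k\otimes P_t$ is that of $H^\bullet(X,E^k)$ with a differential $d_t$ that is holomorphic in $t$ and satisfies
$$d_t=t\,\theta\wedge{}+O(t^2).$$
By Proposition \ref{cup}, $\rank d_t^1\ge\frac12\binom{4k+3}3$ for small $t\ne0$. For these $t$,
\begin{equation}\label{drop}
h^q(E^k\otimes P_t)\le h^q(E^k)-\frac12\binom{4k+3}3\qquad(q=1,2).
\end{equation}

The same description applies near any point of $\C$. It shows that the numbers $h^q(E^k\otimes P_t)$ are constant for $t$ outside a closed discrete set $\Sigma_k\subset\C$. By \eqref{floquet} these constants are the numbers $h^q_\Gamma(E^k)$, which thus satisfy \eqref{drop}. Choose a real $t$ such that $kt\notin\Sigma_k$ for all $k\geq1$, and put $P=P_t$. Since $P^k=P_{kt}$, this proves the theorem for $n=3$.

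For $n>3$, take $X\times(\PP^1)^{n-3}$ with the induced covering. Tensor $E$ with $\cO(-1)$ on $j$ of the new factors and with $\cO(1)$ on the others. By the K\"unneth formula and \eqref{floquet}, all degrees are shifted by $j$ and all dimensions are multiplied by $(k-1)^j(k+1)^{n-3-j}$. As $j$ runs from $0$ to $n-3$, the degrees $1+j$ and $2+j$ cover the range $0<q<n$. The theorem follows from \eqref{drop}.
\end{proof}

\begin{thebibliography}{TCM}
\bibitem[AV]{AV} A. Andreotti, E. Vesentini, Carleman estimates for the Laplace--Beltrami equation on complex manifolds, Publ. Math. IH\'ES 25 (1965), 81--130.
\bibitem[Ar]{Ar} D. Arapura, Frobenius amplitude and strong vanishing theorems for vector bundles, Duke Math. J. 121 (2004), 231--267.
\bibitem[At]{At} M. F. Atiyah, Elliptic operators, discrete groups and von Neumann algebras, Ast\'erisque 32--33 (1976), 43--72.
\bibitem[AHS]{AHS} M. F. Atiyah, N. J. Hitchin, I. M. Singer, Self-duality in four-dimensional Riemannian geometry, Proc. Roy. Soc. London A 362 (1978), 425--461.
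\bibitem[BE]{BE} R. J. Baston, M. G. Eastwood, \emph{The Penrose Transform}, Oxford University Press, 1989.
\bibitem[Bo]{Bo} E. Bombieri, Algebraic values of meromorphic maps, Invent. Math. 10 (1970), 267--287.
\bibitem[CD]{CD} F. Campana, J.-P. Demailly, Cohomologie $L^2$ sur les rev\^etements d'une vari\'et\'e complexe compacte, Ark. Mat. 39 (2001), 263--282. Numbering as in arXiv:math/0002074.
\bibitem[Cr]{Cr} M. Crainic, On the perturbation lemma, and deformations, arXiv:math/0403266.
\bibitem[D85]{De85} J.-P. Demailly, Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie, Ann. Inst. Fourier 35 (1985), 189--229.
\bibitem[D11]{De11} J.-P. Demailly, A converse to the Andreotti--Grauert theorem, Ann. Fac. Sci. Toulouse Math. 20 (2011), no. S2, 123--135.
\bibitem[Ey]{Ey} P. Eyssidieux, Invariants de von Neumann des faisceaux analytiques coh\'erents, Math. Ann. 317 (2000), 527--566.
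\bibitem[GL]{GL} M. Green, R. Lazarsfeld, Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville, Invent. Math. 90 (1987), 389--407.
\bibitem[GS]{GS} M. Gromov, M. A. Shubin, Von Neumann spectra near zero, Geom. Funct. Anal. 1 (1991), 375--404.
\bibitem[Ka]{Ka} M. Kapovich, Conformally flat metrics on 4-manifolds, J. Differential Geom. 66 (2004), 289--301. Numbering as in arXiv:math/0210013.
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Shafarevich Maps and Automorphic Forms}, Princeton University Press, 1995.
\bibitem[Kos]{Kos} B. Kostant, Lie algebra cohomology and the generalized Borel--Weil theorem, Ann. of Math. 74 (1961), 329--387.
\bibitem[K\"u]{Ku} A. K\"uronya, Asymptotic cohomological functions on projective varieties, Amer. J. Math. 128 (2006), 1475--1519.
\bibitem[KPV]{KPV} D. Kyed, H. D. Petersen, S. Vaes, $L^2$-Betti numbers of locally compact groups and their cross section equivalence relations, Trans. Amer. Math. Soc. 367 (2015), 4917--4956.
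\bibitem[Li]{Li} W. Li, Asymptotic cohomological functions and volumes on proper schemes, arXiv:2607.09021.
\bibitem[LSW]{LSW} X. Li, G. Shao, H. Wang, On Bergman kernel functions and weak holomorphic Morse inequalities, arXiv:2208.01994.
\bibitem[L\"u]{Lu} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.
\bibitem[MM]{MM} X. Ma, G. Marinescu, \emph{Holomorphic Morse Inequalities and Bergman Kernels}, Progress in Mathematics 254, Birkh\"auser, 2007.
\bibitem[Mo]{Mo} P. Monsky, The Hilbert--Kunz function, Math. Ann. 263 (1983), 43--49.
\bibitem[Po]{Po} D. Popovici, Regularization of currents with mass control and singular Morse inequalities, J. Differential Geom. 80 (2008), 281--326.
\bibitem[TC]{TC} R. Todor, I. Chiose, Holomorphic Morse inequalities on covering manifolds, arXiv preprint, February 1998.
\bibitem[TCM]{TCM} R. Todor, I. Chiose, G. Marinescu, Morse inequalities for covering manifolds, Nagoya Math. J. 163 (2001), 145--165.
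\bibitem[To]{To} B. Totaro, Line bundles with partially vanishing cohomology, J. Eur. Math. Soc. 15 (2013), 731--754.
\bibitem[Wa]{Wa} H. Wang, On the growth of von Neumann dimension of harmonic spaces of semipositive line bundles over covering manifolds, arXiv:1505.04322.
\end{thebibliography}

\end{document}
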